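\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amscd,amsthm}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Lemma}[Proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[Proposition]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\bbA}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\fV}{\mathfrak V}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\tube}[1]{\mathopen{]}#1\mathclose{[}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spf}{Spf}

\begin{document}

\title[A Torelli theorem for pro-\'etale cohomology]{A Torelli theorem for the $p$-adic pro-\'etale cohomology of Stein spaces and affinoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

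\begin{abstract}
We show that a connected smooth Stein space or affinoid of dimension at least two over $\Cp$ is determined, up to Galois conjugation, by its $p$-adic pro-\'etale cohomology as an abstract graded ring. As an application we compute the continuous automorphisms of the cohomology ring of Drinfeld's upper half space.
\end{abstract}

\maketitle

\section*{Introduction}

Fix a finite extension $K\subset\Cp$ of $\Qp$ and an integer $d\geq 1$. Removing the $K$-rational hyperplanes from $\mathbb P^d_{\Cp}$ gives Drinfeld's upper half space $\cX$, on which $G={\rm GL}_{d+1}(K)$ and $\Gamma_K={\rm Gal}(\overline{\Q}_p/K)$ act. For any rigid analytic variety $X$ over $\Cp$, put
$$H^s(X)=H^s_{\text{pro\'et}}(X,\Qp(s)),\qquad H^\ast(X)=\bigoplus\nolimits_{s\geq0}H^s(X).$$
Colmez, Dospinescu and Nizio{\l} \cite{CDN} constructed exact sequences
$$0\to\Omega^{s-1}(\cX)/\ker d\to H^s(\cX)\to\Hom(v_s,\Qp)\to0,\qquad 1\leq s\leq d,$$
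where $v_s=v^G_{P_{(d-s+1,1,\ldots,1)}}(\Qp)$ is a smooth generalized Steinberg representation. Other proofs are due to Orlik \cite{O} and Bosco \cite{Bo}. Orlik also describes the left hand term as a representation of $G$, and he points out that these groups are finer invariants than the de Rham cohomology computed in \cite{SS}. Similar sequences are now known for all smooth Stein spaces \cite{CN2}.

How much of a space does its pro-\'etale cohomology remember? The known answers concern linear invariants. Colmez and Nizio{\l} \cite{CN2} recover the de Rham and Hyodo--Kato cohomology of a smooth Stein space defined over $K$ from the topological Galois modules $H^s$. The aim of this paper is to show that the cup product recovers the space itself, and that neither the Galois action nor the topology is needed for this.

Let $\Gamma=\Gamma_{\Qp}$ be the group of continuous automorphisms of $\Cp$. For $\tau\in\Gamma$ write $X^\tau=X\otimes_{\Cp,\tau}\Cp$. A \emph{semilinear morphism} $Y\to X$ is a $\Cp$-morphism $Y\to X^\tau$, for some $\tau$, followed by the projection $X^\tau\to X$ of adic spaces. For smooth $X$ we denote by $\omega:H^s(X)\to\Omega^s(X)$ the Hodge--Tate map. We prove the following.

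\medskip
{\it\noindent{\bf Theorem:} i) Let $X$ and $Y$ be connected smooth rigid varieties over $\Cp$ of dimension $\geq2$, each of which is Stein or affinoid. For every isomorphism $\Phi:H^\ast(X)\to H^\ast(Y)$ of abstract graded rings, there is a unique pair consisting of a semilinear isomorphism $u:Y\to X$ and a scalar $\lambda\in\Cp^\times$ such that
$$\omega(\Phi(a))=\lambda\cdot u^\ast\omega(a)\quad\text{for all }a\in H^1(X).$$
In particular, $H^\ast(X)\cong H^\ast(Y)$ if and only if $Y\cong X^\tau$ for some $\tau\in\Gamma$.

\smallskip
ii) Let $d\geq2$, and let $\Gamma(K)\subset\Gamma$ be the group of those $\tau$ with $\tau(K)=K$. The group of continuous automorphisms of the graded ring $H^\ast(\cX)$ is
$$\Qp^\times\times\big({\rm PGL}_{d+1}(K)\rtimes\Gamma(K)\big),$$
where $\lambda\in\Qp^\times$ acts on $H^s(\cX)$ by $\lambda^s$. The abstract graded ring $H^\ast(\cX)$ determines $d$ and the isomorphism class of $K$.}
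\medskip

Part i) applies for instance, in dimension $\geq 2$, to the connected components of all finite levels of the Drinfeld and Lubin--Tate towers and to analytifications of smooth affine varieties. For affinoids it is a statement about ordinary $p$-adic \'etale cohomology. It fails for curves, for proper varieties, and for $\ell$-adic or de Rham cohomology (Remark \ref{sharp}). For $K=\Qp$, part ii) says that the automorphism group is $\Qp^\times\times{\rm PGL}_{d+1}(\Qp)\times{\rm Gal}(\overline{\Q}_p/\Qp)$.

The proof of i) uses only the abelian group $H^1$ and the kernel of the cup product on it. It follows that a connected smooth affinoid of dimension $\geq 2$ is determined by the maximal two-step nilpotent pro-$p$ quotient of its geometric fundamental group (Corollary \ref{pi1}). We also treat homomorphisms which are not invertible, with an arbitrary smooth $Y$ (Theorem \ref{hom}).

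The closest earlier results that we know are birational. Bogomolov's program \cite{BT2} aims to recover a function field of dimension $\geq2$ over an algebraically closed field from its two-step nilpotent pro-$\ell$ Galois group; see the recent preprint \cite{OA} for arbitrary constant fields. Bogomolov and Tschinkel \cite{BT1} recover such a field in characteristic zero from its Milnor $K$-groups in degrees one and two. Topaz \cite{To} proves a Torelli theorem for function fields, using the mixed Hodge structure on $H^1$ and the kernel of the cup product. The idea of working with this kernel comes from these papers. The use of the Hodge--Tate map to produce differential forms in anabelian geometry goes back to Mochizuki \cite{M}. There is also an analogy with the reconstruction of a manifold from its Lie algebra of vector fields \cite{SP}.

The paper has four sections. In Section 1 we attach a class $e(f)\in H^1(X)$ to every function $f$ and show that $e(f)\cup e(g)$ satisfies the identity of a cyclic $1$-cocycle. In Section 2 we use formal models to show that the kernel of $\omega$ carries no non-zero cocycle of this kind. Section 3 contains the main algebraic step: a non-zero cyclic cocycle of the form $Df\wedge Dg$ determines a ring homomorphism along which $D$ is a derivation. This takes the place of the theory of commuting pairs in Bogomolov's program. In Section 4 we combine these results.

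\vspace{0.4cm}
{\it Notation:} Rigid varieties are separated and defined over $\Cp$, unless another field is named. We regard them as adic spaces. A Stein space is an admissible increasing union of affinoids $U_n\Subset U_{n+1}$ such that $\cO(U_{n+1})\to\cO(U_n)$ has dense image. Coherent sheaves on it are acyclic \cite{K}. A connected smooth Stein space has a closed immersion into some $\bbA^N$ \cite{L}, and an affinoid has one into a closed unit polydisc. In both cases we call the coordinates $T_1,\ldots,T_N$. By acyclicity, every function on such an $X$ extends to the ambient space, and the products of the $dT_i$ generate the $\cO(X)$-modules $\Omega^s(X)$. We often use the identity theorem: a form on a connected smooth variety is zero if it vanishes on a non-empty open subset.

\section{Some preliminaries}

Let $X$ be smooth and let $\nu:X_{\text{pro\'et}}\to X_{\text{\'et}}$ be the projection. For a unit $w$ let $\kappa(w)\in H^1(X)$ be its Kummer class. By \cite[Prop.~3.23, Lemma~3.24]{S} there are $\cO_X$-linear isomorphisms $R^s\nu_\ast\widehat\cO(s)\cong\Omega^s$, compatible with products and characterized by sending the image of $\kappa(w)$ to $dw/w$. The map $\Qp\to\widehat\cO$ and the edge map of the Leray spectral sequence therefore give a ring homomorphism
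$$\omega:H^\ast(X)\to\Omega^\ast(X),\qquad\omega(\kappa(w))=dw/w.$$
It commutes with pull-back along semilinear morphisms. We put
$$N(X)=\ker\big(\omega:H^1(X)\to\Omega^1(X)\big).$$

Let $\mathfrak m$ be the maximal ideal of $\cO_{\Cp}$ and let $\widetilde U=\varprojlim_{x\mapsto x^p}(1+\mathfrak m\widehat\cO^+)$. The map $(x_n)\mapsto\log x_0$ gives an exact sequence of pro-\'etale sheaves of $\Qp$-modules
\begin{equation}\label{log}
0\to\Qp(1)\to\widetilde U\to\widehat\cO\to0,
\end{equation}
cf.\ \cite{EGN}. (It is surjective because locally $\exp(p^mf)$ converges for large $m$ and has compatible $p$-power roots on a pro-\'etale cover.) Let
$$e:\cO(X)\to H^1(X)$$
be the connecting homomorphism. It vanishes on $\Cp$. If $w-1$ is topologically nilpotent, then $e(\log w)=\kappa(w)$. On an affinoid every function has the form $p^{-m}\log w$. Hence
$$\omega(e(f))=df.$$

\begin{Lemma}\label{cup}
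Let $X$ be connected, smooth, and Stein or affinoid. Let $a\in H^1(X)$ and write $\omega(a)=\sum_ig_i\,df_i$ as a finite sum. Then for all $h\in\cO(X)$,
\begin{equation}\label{module}
e(h)\cup a=\sum\nolimits_ie(hg_i)\cup e(f_i).
\end{equation}
In particular, for all $f,g,h\in\cO(X)$,
\begin{equation}\label{cyclic}
e(fg)\cup e(h)+e(gh)\cup e(f)+e(hf)\cup e(g)=0.
\end{equation}
\end{Lemma}

\begin{proof}
Since $\cO$ is acyclic on $X_{\text{\'et}}$, the edge map identifies the $\cO(X)$-module $H^1(X,\widehat\cO(1))$ with $\Omega^1(X)$. Let $\delta:\Omega^1(X)\to H^2(X)$ be the connecting homomorphism of the Tate twist of (\ref{log}). Connecting homomorphisms commute with cup products, so $e(h)\cup a=\delta(h\,\omega(a))$. For the same reason $e(hg_i)\cup e(f_i)=\delta(hg_i\,df_i)$. This proves (\ref{module}). For (\ref{cyclic}), take $a=e(fg)$ and use anticommutativity.
\end{proof}

A \emph{closed box} is a product of closed annuli $\{r_i\leq|t_i|\leq R_i\}$, $1\leq i\leq k$, and of closed discs around $0$. Open boxes are defined with strict inequalities. For closed boxes we write $B'\Subset B$ if all inner radii of $B'$ are strictly larger, and all outer radii strictly smaller, than those of $B$.

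\begin{Lemma}\label{box}
Let $B'\Subset B$ be closed boxes and $a\in H^1(B)$. Then
$$a|_{B'}=e(f)+\sum\nolimits_{i=1}^kc_i\,\kappa(t_i)$$
for some $f\in\cO(B')$ and $c_i\in\Qp$. If $\omega(a)=0$, then $a|_{B'}=0$.
\end{Lemma}

\begin{proof}
As $B$ is quasi-compact, we may assume that $a\in H^1(B,\Zp(1))$. We have ${\rm Pic}(B)=0$ by \cite[Thm.~3.25]{vP}, so this group is $\varprojlim_n\cO(B)^\times/\cO(B)^{\times p^n}$. Thus $a=\sum_{n\geq0}p^n\kappa(w_n)$ for suitable units $w_n$.

Each $w_n$ is the product of a constant, a Laurent monomial in $t_1,\ldots,t_k$, and a function $1+g_n$, where $|g_n|_B<1$ and $g_n$ has no constant term. The constants have trivial Kummer class, and the monomials contribute $\sum c_i\kappa(t_i)$. There is a $\rho<1$ such that restriction to $B'$ multiplies the norm of each non-constant monomial by at most $\rho$. So $|g_n|_{B'}\leq\rho$ for all $n$. Therefore $w=\prod_n(1+g_n)^{p^n}$ converges on $B'$, and the product over $n\geq m$ is a $p^m$-th power. The remaining contribution to $a|_{B'}$ is thus $\kappa(w)=e(\log w)$.

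Finally, if $df+\sum c_i\,dt_i/t_i=0$, then all $c_i$ vanish and $f$ is constant.
\end{proof}

Applying the lemma to small polydiscs, we see that $\omega(a)$ is a \emph{closed} form for every smooth $X$ and every $a\in H^1(X)$.

We now recall what we need from the comparison theorem for Stein spaces. Parts a) and b) are \cite[Thm.~6.14]{CN2} and its proof, see also \cite[Thm.~3.17]{EGN} and \cite{CN1}. Part c) is contained in \cite[Thm.~1.3, Thm.~1.8]{CDN} and \cite[Thm.~4.5]{IS}.

\begin{Theorem}\label{comparison}
Let $X=\bigcup_nU_n$ be a smooth Stein space and $s\geq1$.

a) We have $H^s(X)=\varprojlim_nH^s(U_n)$, and this is a Fr\'echet space.

b) Put ${\rm HK}^s(X)=(H^s_{\rm HK}(X)\widehat\otimes B^+_{\rm st})^{N=0,\varphi=p^s}$. There is a commutative diagram with strictly exact rows, functorial in $X$,
$$\minCDarrowwidth14pt
\begin{CD}
0@>>>\Omega^{s-1}(X)/\ker d@>>>H^s(X)@>>>{\rm HK}^s(X)@>>>0\\
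@. @| @VV{\beta}V @VVV\\
0@>>>\Omega^{s-1}(X)/\ker d@>d>>\Omega^s(X)^{d=0}@>>>H^s_{\rm dR}(X)@>>>0.
\end{CD}$$
For affine spaces and open polydiscs, both right hand terms vanish.

c) For $X=\cX$ and $s\leq d$, the right vertical map is the inclusion $\Hom(v_s,\Qp)\subset\Hom(v_s,\Cp)$, with the topologies of pointwise convergence. The classes of the forms $d\log(l_1/l_0)\wedge\cdots\wedge d\log(l_s/l_0)$, where the $l_i$ are non-zero $K$-rational linear forms, span a dense subspace of $H^s_{\rm dR}(\cX)$. For $s>d$ we have $H^s(\cX)=0$. \qed
\end{Theorem}

Part i) of the main theorem uses only a), with $s=2$. For part ii) we have to compare $\beta$, which is defined by syntomic cohomology, with $\omega$.

\begin{Lemma}\label{beta}
For $s\geq 1$ there is a constant $c_s\in\Cp^\times$ such that $\beta=c_s\omega$ on $H^s(X)$ for every smooth Stein space $X$.
\end{Lemma}

\begin{proof}
The class $b=e(T_1)\cup\cdots\cup e(T_s)\in H^s(\bbA^s)$ is invariant under translations. Hence $\beta(b)=c_s\,dT_1\wedge\cdots\wedge dT_s$ for a constant $c_s$. It is non-zero, since $\omega(b)\neq0$ and $\beta$ is injective for $\bbA^s$. By functoriality, $\beta=c_s\omega$ on all classes $e(f_1)\cup\cdots\cup e(f_s)$. On an open polydisc, $\beta$ is a bijection onto the exact forms, and each exact form is a finite sum of forms $c_s\,df_1\wedge\cdots\wedge df_s$. So these classes generate $H^s$ there. The general case follows by restriction to open polydiscs.
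\end{proof}

\section{The kernel of the Hodge--Tate map}

The space $N(Y)$ can be infinite-dimensional. For an affinoid $Y$ it contains the Artin--Schreier--Witt classes of the reduction. We show in this section that the cup product on it is nevertheless small.

Fix an isomorphism $\Zp(1)\cong\Zp$, and let $Y$ be a connected smooth affinoid. Then $H^1(Y,\Zp)=\Hom_{\rm cont}(\pi_1(Y),\Zp)$ is torsion-free and $H^1(Y)=H^1(Y,\Zp)[1/p]$. Put
$$N^+=N(Y)\cap H^1(Y,\Zp).$$
A class $a\in H^1(Y,\Zp)$ is a compatible system of $\Z/p^n$-torsors $P_n\to Y$. We say that $a$ \emph{splits} over a rigid variety $T\to Y$ if every $P_n$ has a section over $T$. If $v$ is a closed point of a formal model, we denote by $\tube v$ its tube in the generic fibre.

\begin{Lemma}\label{semistable}
Let $\fV$ be a strictly semistable formal scheme over $\cO_{\Cp}$, with a morphism from its generic fibre to $Y$. Then every $a\in N^+$ splits over $\tube v$, for every closed point $v$ of $\fV$.
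\end{Lemma}

\begin{proof}
First let $T\to Y$ be an open box. It is an increasing union of closed boxes $B_m\Subset B_{m+1}$. By Lemma \ref{box} and torsion-freeness, $a$ vanishes in each $H^1(B_m,\Zp)$. Since the $B_m$ are connected, a section of $P_n$ over $B_1$ extends uniquely to every $B_m$. So $a$ splits over $T$.

The formal scheme $\fV$ is locally \'etale over $\Spf\cO_{\Cp}\langle t_0,\ldots,t_m\rangle/(t_0\cdots t_k-\pi)$ with $0\neq\pi\in\mathfrak m$, and \'etale maps induce isomorphisms on tubes of closed points. So $\tube v$ is the product of an open polydisc and a space
$$\{(t_1,\ldots,t_k)\ :\ |t_i|<1,\ |t_1\cdots t_k|>|\pi|\},$$
possibly with a smaller $k\geq 0$. The valuations of $t_1,\ldots,t_k$ define a continuous map from $\tube v$ to an open simplex $\Sigma\subset\mathbb R^k$. If $Q\subset\Sigma$ is a product of open intervals with rational end points, then its preimage is an open box. This box is connected and $P_n$ is trivial over it. Hence the direct image on $\Sigma$ of the sheaf of sections of $P_n$ is locally constant, with $p^n$ elements in each stalk. As $\Sigma$ is convex, it has a global section.
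\end{proof}

\begin{Lemma}\label{model}
There is a formal model $\fY$ of $Y$, proper over $\Spf\cO(Y)^\circ$, whose special fibre $Z$ has the following property: $N^+$ lies in the image of $H^1(Z,\Zp)\to H^1(Y,\Zp)$.
\end{Lemma}

\begin{proof}
We use two facts on smooth affinoids over $\Cp$. The ring of power-bounded elements is topologically of finite type, and it is finite over any other formal model of the affinoid algebra; finite morphisms induce finite morphisms of these rings \cite[\S6.4]{BGR}. Further, the tubes of the closed points of the canonical reduction are connected \cite[Satz~6.1]{B}.

By \cite[Thm.~3.4.1]{Te} there is an \'etale surjection $V\to Y$ such that $V$ is quasi-compact and has a strictly semistable model $\fV$. By flattening \cite[Thm.~5.2, Cor.~5.3]{BL} it extends to a flat quasi-finite morphism $\fV'\to\fY$, where $\fV'$ and $\fY$ are admissible blow-ups of $\fV$ and $\Spf\cO(Y)^\circ$. This morphism is surjective. We replace $\fY$ by its normalization in the generic fibre, which is finite over it, and $\fV'$ by the corresponding base change. Now $R=R[1/p]^\circ$ for each open affine $\Spf R\subset\fY$.

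Let $a\in N^+$, let $y$ be a closed point of $\fY$, and choose $v\in\fV'$ above $y$. The tube $\tube v$ lies in the tube of a closed point of $\fV$. So $a$ splits over it by Lemma \ref{semistable}. After base change to an \'etale neighbourhood of $y$, our quasi-finite morphism is finite on an open neighbourhood of $v$ which contains no other point above $y$. Hence $\tube v\to\tube y$ is a finite \'etale cover of the connected space $\tube y$. The character $a$ of the profinite fundamental group of $\tube y$ thus vanishes on an open subgroup. Since $\Zp$ is torsion-free, it vanishes. So $a$ splits over $\tube y$.

Let ${\rm Sp}\,A$ be the restriction of $P_n$ to ${\rm Sp}\,R[1/p]$. For a closed point $y\in\Spf R$, the points of $\Spf A^\circ$ above $y$ correspond to the connected components of $P_n|_{\tube y}$. These are permuted simply transitively by $\Z/p^n$. Thus $\Z/p^n$ acts freely on the maximal ideals of $A^\circ$, and the ring of invariants is $R$. It follows that $R\to A^\circ$ is an \'etale $\Z/p^n$-torsor. These torsors are functorial. They glue to a compatible system on $\fY$ with generic fibre $(P_n)$. As $\fY$ and $Z$ have the same \'etale site, the lemma follows.
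\end{proof}

\begin{Proposition}\label{isotropic}
Let $Y$ be a smooth affinoid. There is a $\Qp$-subspace $N_0\subset N(Y)$ of finite codimension with $N_0\cup N_0=0$ in $H^2(Y)$.
\end{Proposition}

\begin{proof}
We may assume that $Y$ is connected. The scheme $Z$ of Lemma \ref{model} is proper over an affine $\overline{\mathbb F}_p$-variety. Its Stein factorization gives a proper surjection $q:Z\to S$ with connected fibres onto an affine variety $S$. Put $M_n=H^0(S,R^1q_\ast\Z/p^n)$ and $M=\varprojlim_nM_n$. Since $q_\ast\Z/p^n=\Z/p^n$, we have exact sequences
$$0\to H^1(S,\Zp)\to H^1(Z,\Zp)\to M\qquad\text{and}\qquad0\to M_n\to M_{n+1}\to M_1.$$
The groups $M_n$ are finite by the finiteness theorem for proper morphisms \cite[XIV, Thm.~1.1]{SGA4}, which allows $p$-torsion coefficients. In the limit, the second sequence gives $M/pM\subset M_1$. So the compact $\Zp$-module $M$ is finitely generated.

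Let $N_0$ be the intersection of $N(Y)$ with the image of $H^1(S,\Zp)[1/p]$. By Lemma \ref{model} it has finite codimension in $N(Y)$. Artin--Schreier theory gives $H^2(S,\Z/p^n)=0$ for all $n$. Hence the transition maps of the system $H^1(S,\Z/p^n)$ are surjective, and the continuous cohomology group $H^2(S,\Zp)$ vanishes. The map $H^\ast(S,\Zp)\to H^\ast(Y,\Zp)$ comes from a morphism of \'etale sites, so it respects cup products. Thus $N_0\cup N_0=0$.
\end{proof}

\begin{Corollary}\label{nococycle}
Let $Y$ be smooth, and Stein or affinoid. Let $A$ be a commutative $\Cp$-algebra and $\psi:A\to N(Y)$ an additive map with $\psi(\Cp)=0$ and
$$\psi(fg)\cup\psi(h)+\psi(gh)\cup\psi(f)+\psi(hf)\cup\psi(g)=0\qquad(f,g,h\in A).$$
Then $\psi(f)\cup\psi(g)=0$ for all $f,g\in A$.
\end{Corollary}

\begin{proof}
By Theorem \ref{comparison} a) we may assume that $Y$ is affinoid. Let $\ell:H^2(Y)\to\Qp$ be any linear form. By Proposition \ref{isotropic}, the radical of the alternating form $\ell(a\cup b)$ on $N(Y)$ has finite codimension: it contains every element of $N_0$ which is orthogonal to a fixed complement of $N_0$.

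Extend $\psi$ to a $\Qp$-linear map on $B=A\otimes_\Q\Qp$, where $\Qp$ acts on the second factor. Put $\phi(f,g)=\ell(\psi(f)\cup\psi(g))$. The radical $R\subset B$ of $\phi$ has finite codimension. For $c\in\Cp\otimes1$, $f\in R$ and $h\in B$ we have
$$\phi(cf,h)=-\phi(fh,c)-\phi(hc,f)=0.$$
So the field $\Cp$ acts by $\Qp$-linear maps on the finite-dimensional space $B/R$. It contains a root of the $p^m$-th cyclotomic polynomial for every $m$. These polynomials are irreducible over $\Qp$ and their degrees are unbounded. Hence $B/R=0$, that is, $\phi=0$.
\end{proof}

\section{Multiplicative maps}

We call an additive map $\Phi:H^1(X)\to H^1(Y)$ \emph{multiplicative} if
$$\sum\nolimits_ia_i\cup b_i=0\quad\Longrightarrow\quad\sum\nolimits_i\Phi(a_i)\cup\Phi(b_i)=0$$
for all finite sums. A homomorphism of graded rings is multiplicative in degree one. We do not assume continuity or $\Qp$-linearity. The study of these maps rests on the following lemma.

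\begin{Lemma}\label{derivation}
Let $A$ be a commutative $\Q$-algebra, $F$ a field of characteristic zero and $W$ an $F$-vector space. Let $D:A\to W$ be an additive map whose image spans a subspace of dimension $\geq2$. Suppose that
\begin{equation}\label{wedge}
D(fg)\wedge Dh+D(gh)\wedge Df+D(hf)\wedge Dg=0
\end{equation}
in $\bigwedge^2_FW$ for all $f,g,h\in A$. Then there is a unique map $\sigma:A\to F$ with
\begin{equation}\label{leibniz}
D(fg)=\sigma(f)\,Dg+\sigma(g)\,Df\qquad(f,g\in A),
\end{equation}
and $\sigma$ is a ring homomorphism.
\end{Lemma}

\begin{proof}
By hypothesis, for each $f$ there is an $h$ with $Dh\notin F\cdot Df$. The identity (\ref{leibniz}) for the pair $(f,h)$ determines $\sigma(f)$. This proves uniqueness.

For existence, extend $D$ linearly to the $F$-algebra $B=A\otimes_\Q F$. The identity (\ref{wedge}) is trilinear, so it holds on $B$. For $f=g=h$ it gives
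$$D(f^2)\wedge Df=0\qquad(f\in B).$$
Let $B_0\subset B$ be a finite-dimensional subspace on which $D$ has rank $\geq2$. For a linear form $\alpha$ on $W$, consider the linear form $l_\alpha(f)=\alpha(Df)$ and the quadratic form $q_\alpha(f)=\alpha(D(f^2))$ on $B_0$. Then $q_\alpha l_\gamma=q_\gamma l_\alpha$ as polynomials on $B_0$, for all $\alpha,\gamma$. Choose $\alpha,\alpha'$ such that $l_\alpha$ and $l_{\alpha'}$ are linearly independent. Then $l_\alpha$ divides $q_\alpha$, say $q_\alpha=2\sigma l_\alpha$ with a linear form $\sigma$ on $B_0$. It follows that $q_\gamma=2\sigma l_\gamma$ for every $\gamma$. In other words,
$$D(f^2)=2\sigma(f)\,Df\qquad(f\in B_0).$$
This identity determines the linear form $\sigma$. So the forms for varying $B_0$ glue to a linear form on $B$. Polarization gives (\ref{leibniz}).

Expanding $D(fg\cdot h)=D(f\cdot gh)$ by (\ref{leibniz}), we get
$$\big(\sigma(fg)-\sigma(f)\sigma(g)\big)Dh=\big(\sigma(gh)-\sigma(g)\sigma(h)\big)Df.$$
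For $Dh\notin F\cdot Df$ this gives $\sigma(fg)=\sigma(f)\sigma(g)$. Finally $Dh=\sigma(1)Dh+\sigma(h)D1$, and for $Dh\notin F\cdot D1$ this gives $\sigma(1)=1$.
\end{proof}

The next lemma is a non-archimedean variant of a theorem of Bers \cite{Bs} on rings of holomorphic functions.

\begin{Lemma}\label{continuity}
Let $X,Y$ be connected and smooth, with $X$ Stein or affinoid. Let $\sigma:\cO(X)\to\cO(Y)$ be a homomorphism of abstract rings such that $\sigma(\Cp)\subset\Cp$ and $\sigma(\cO(X))\not\subset\Cp$. Then $\sigma=u^\ast$ for a unique semilinear morphism $u:Y\to X$.
\end{Lemma}

\begin{proof}
We first show that $\tau=\sigma|_{\Cp}$ is continuous. Choose $f$ such that $\sigma(f)$ is not constant. Its differential is non-zero at some classical point. So $\sigma(f):Y\to\bbA^1$ has a section $j$ over some small disc $\Delta\subset\bbA^1$. Choose a centre $b$ of $\Delta$ which is algebraic over $\Q$, and let $z$ be the standard coordinate minus $b$. Since $\tau(\overline\Q)=\overline\Q$, we can write $b=\tau(b')$. Consider the ring homomorphism
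$$\rho:\cO(\bbA^1)\to\cO(\Delta)\subset\Cp[[z]],\qquad\rho(P)=j^\ast\sigma\big(P(f-b')\big).$$
It extends $\tau$ and maps the coordinate $T$ to $z$. Reducing modulo the powers of $z$, we find $\rho(\sum a_nT^n)=\sum\tau(a_n)z^n$.

Suppose that $\tau$ is not continuous. Being $\Q$-linear, it is then unbounded on every neighbourhood of $0$. So there are $a_n$ with $|a_n|\leq p^{-n^2}$ and $|\tau(a_n)|\geq p^{n^2}$. The series $\sum a_nT^n$ is entire, but its image under $\rho$ has radius of convergence $0$. This is a contradiction. Thus $\tau$ is continuous. It restricts to a $\Qp$-automorphism of $\overline\Q_p$, and hence $\tau\in\Gamma$.

Replacing $X$ by $X^\tau$, we may assume that $\sigma$ is $\Cp$-linear. Let $X\subset E$ be a closed immersion into $\bbA^N$ or into the closed unit polydisc. Every $\Cp$-algebra homomorphism $\chi:\cO(E)\to\Cp$ is the evaluation at $x=(\chi(T_i))_i$. Indeed, $x$ lies in $E$ because no $T_i-x_i$ is a unit, and $g-g(x)$ lies in the ideal generated by the $T_i-x_i$ for every $g\in\cO(E)$. We apply this to $\chi(g)=\sigma(g|_X)(y)$ for all classical points $y$ of $Y$. It follows that the functions $\sigma(T_i)$ define a morphism $u:Y\to E$ with $u^\ast g=\sigma(g|_X)$ for all $g$. In particular $u$ factors through $X$, and $u^\ast=\sigma$. It is unique since it is determined by the $u^\ast T_i$.
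\end{proof}

We call a multiplicative map $\Phi$ \emph{non-degenerate} if
$$\omega(\Phi e(f))\wedge\omega(\Phi e(g))\neq0\quad\text{for some }f,g\in\cO(X).$$
For example, if $X$ is Stein or affinoid, then pull-back along a morphism $Y\to X$ is non-degenerate exactly when the morphism has generic rank $\geq2$.

\begin{Theorem}\label{hom}
Let $X,Y$ be connected and smooth, with $X$ Stein or affinoid. Let $\Phi:H^1(X)\to H^1(Y)$ be multiplicative and non-degenerate. Then one of the following holds.

a) The set $\omega(\Phi(H^1(X)))$ lies in a finite-dimensional $\Cp$-subspace of $\Omega^1(Y)$.

b) There is a unique pair consisting of a semilinear morphism $u:Y\to X$ and a scalar $\lambda\in\Cp^\times$ such that $\omega(\Phi(a))=\lambda\cdot u^\ast\omega(a)$ for all $a\in H^1(X)$.
\end{Theorem}

\begin{proof}
Put $D=\omega\circ\Phi\circ e:\cO(X)\to\Omega^1(Y)$. This map is additive, vanishes on $\Cp$ and takes values in closed forms. It satisfies (\ref{wedge}) by (\ref{cyclic}).

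\smallskip
\emph{Step 1: a ring homomorphism.} Let $V\subset Y$ be a connected open affinoid on which $\Omega^1$ is free. Let $F$ be the fraction field of $\cO(V)$ and $W=\Omega^1(V)\otimes_{\cO(V)}F$. By non-degeneracy and the identity theorem, the image of $D$ spans a subspace of $W$ of dimension $\geq2$. Lemma \ref{derivation} gives a ring homomorphism $\sigma_V:\cO(X)\to F$.

We claim that it takes values in $\cO(V)$. Suppose that $Df\neq0$, and let $k\in\cO(V)$ be a non-zero coefficient of $Df$ in a basis of $\Omega^1(V)$. The form $D(f^{n+1})=(n+1)\sigma_V(f)^nDf$ is holomorphic for all $n$. So $\cO(V)[\sigma_V(f)]\subset k^{-1}\cO(V)$. As $\cO(V)$ is noetherian and normal, we get $\sigma_V(f)\in\cO(V)$. Every $f$ with $Df=0$ is a difference of two functions on which $D$ does not vanish. This proves the claim.

By the uniqueness in Lemma \ref{derivation}, the $\sigma_V$ are compatible with restriction. They glue to a ring homomorphism $\sigma:\cO(X)\to\cO(Y)$ which satisfies (\ref{leibniz}).

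\smallskip
\emph{Step 2: comparison of $D$ with $d\circ\sigma$.} Differentiate (\ref{leibniz}). Since all values of $D$ are closed, we obtain
\begin{equation}\label{closed}
d\sigma(f)\wedge Dg+d\sigma(g)\wedge Df=0.
\end{equation}
We work in $W$, for one $V$. If $Df=0$, then $d\sigma(f)\wedge Dg=0$ for all $g$, so $d\sigma(f)=0$. If $Df\neq0$, then (\ref{closed}) with $g=f$ gives $d\sigma(f)=\mu_fDf$ for some $\mu_f\in F$. If $Df\wedge Dg\neq0$, then (\ref{closed}) gives $\mu_f=\mu_g$. If $Df$ and $Dg$ are non-zero and proportional, we get the same equality by comparing both with a third function. So there is a single $\mu\in F$ with
\begin{equation}\label{mu}
d\sigma(f)=\mu\,Df\quad\text{for all }f\in\cO(X).
\end{equation}
Differentiating again gives $d\mu\wedge Df=0$ for all $f$. Hence $d\mu=0$ and $\mu\in\Cp$. By the identity theorem, (\ref{mu}) holds on all of $Y$. In particular $\sigma(\Cp)\subset\Cp$.

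\smallskip
\emph{Step 3: arbitrary classes.} Let $a\in H^1(X)$ and write $\omega(a)=\sum_ig_i\,dT_i$. From (\ref{module}) and (\ref{leibniz}) we get, for all $h$,
$$Dh\wedge\omega(\Phi(a))=Dh\wedge\sum\nolimits_i\sigma(g_i)\,DT_i+\sigma(h)\sum\nolimits_iDg_i\wedge DT_i.$$
The case $h=1$ shows that the last sum is zero. Since the $Dh$ span a space of dimension $\geq2$, it follows that
\begin{equation}\label{general}
\omega(\Phi(a))=\sum\nolimits_i\sigma(g_i)\,DT_i.
\end{equation}

If $\mu=0$, then $\sigma$ takes values in $\Cp$, and (\ref{general}) gives a). If $\mu\neq0$, then $\sigma=u^\ast$ by Lemma \ref{continuity}, and (\ref{mu}) and (\ref{general}) give the formula in b) with $\lambda=\mu^{-1}$. For any pair $(u,\lambda)$ as in b) we have $Df=\lambda\,d(u^\ast f)$. So $u^\ast$ satisfies (\ref{leibniz}) and must equal $\sigma$. This determines $u$, and then $\lambda$.
\end{proof}

\begin{Remark}
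Let $X=Y=\bbA^n$ with $n\geq2$. By Lemma \ref{beta}, the map $\omega$ identifies $H^s(X)$ with the closed $s$-forms for $s\geq1$. Replacing a form by the constant form with the same value at the origin is a non-degenerate ring endomorphism of type a). Multiplication by $\lambda^s$ in degree $s$ is an automorphism for every $\lambda\in\Cp^\times$. So case a) occurs, and in case b) the scalar need not lie in $\Qp$.
\end{Remark}

\section{Proof of the main theorem}

The following statement contains part i) of the main theorem.

\begin{Theorem}\label{torelli}
Let $X$ and $Y$ be connected and smooth of dimension $\geq2$, each Stein or affinoid. Let $\Phi:H^1(X)\to H^1(Y)$ be an isomorphism of abelian groups such that $\Phi$ and $\Phi^{-1}$ are multiplicative. Then there is a unique pair consisting of a semilinear isomorphism $u:Y\to X$ and a scalar $\lambda\in\Cp^\times$ such that $\omega\circ\Phi=\lambda\cdot u^\ast\circ\omega$.
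\end{Theorem}

\begin{proof}
We first show that $\Phi$ is non-degenerate. Put $D=\omega\circ\Phi\circ e$ and suppose that $Df\wedge Dg=0$ for all $f,g$. By (\ref{module}) we then have $Dh\wedge\omega(\Phi(a))=0$ for all $h\in\cO(X)$ and $a\in H^1(X)$. Since $\Phi$ is surjective, $Dh\wedge dg=0$ for all $g\in\cO(Y)$. The $dg$ generate $\Omega^1_Y$, which has rank $\geq2$. Hence $D=0$.

This means that $\psi=\Phi\circ e$ takes values in $N(Y)$. By (\ref{cyclic}) it satisfies the hypotheses of Corollary \ref{nococycle}. So $\psi(f)\cup\psi(g)=0$ for all $f,g$. As $\Phi^{-1}$ is multiplicative, we get $e(f)\cup e(g)=0$, and thus $df\wedge dg=0$, for all $f,g\in\cO(X)$. This contradicts $\dim X\geq2$.

So Theorem \ref{hom} applies. Case a) is excluded, because $\omega(H^1(Y))$ contains the infinite-dimensional space $d\cO(Y)$. We obtain a unique pair $(u,\lambda)$, and in the same way a pair $(u',\lambda')$ for $\Phi^{-1}$. Then
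$$\omega(a)=\lambda'\,u'^\ast(\lambda)\cdot(u\circ u')^\ast\omega(a)\quad\text{for all }a\in H^1(X).$$
The uniqueness statement for the identity map of $H^1(X)$ gives $u\circ u'={\rm id}$. By symmetry $u'\circ u={\rm id}$.
\end{proof}

With a Galois action, the ambiguity by $\Gamma$ disappears.

\begin{Corollary}\label{galois}
In Theorem \ref{torelli}, suppose that $X$ and $Y$ are the base changes of Stein spaces or affinoids $X_0$ and $Y_0$ over $K$, and that $\Phi$ is $\Gamma_K$-equivariant. Then $\lambda\in K^\times$, and $u$ is the base change of a $K$-isomorphism $Y_0\to X_0$.
\end{Corollary}

\begin{proof}
Let $\gamma\in\Gamma_K$. The uniqueness statement for $\Phi\circ\gamma=\gamma\circ\Phi$ shows that $\gamma(\lambda)=\lambda$ and that $u^\ast:\cO(X)\to\cO(Y)$ commutes with $\gamma$. In particular $\tau=u^\ast|_{\Cp}$ centralizes $\Gamma_K$. So $\tau$ stabilizes every finite extension $L$ of $K$ and acts trivially on $\Gamma_L^{\rm ab}$. By local class field theory it acts trivially on $L^\times$. Hence $\tau=1$. By the Ax--Sen--Tate theorem, $\lambda\in K$ and $u^\ast$ maps $\cO(X_0)=\cO(X)^{\Gamma_K}$ isomorphically onto $\cO(Y_0)$. Thus $u$ and $u^{-1}$ are defined over $K$.
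\end{proof}

The next corollary is an analogue for affinoids of the reconstruction statement in Bogomolov's program. Let $\Pi^c(X)$ be the maximal pro-$p$ quotient of $\pi_1(X)$ which is nilpotent of class $\leq2$.

\begin{Corollary}\label{pi1}
Let $X$ and $Y$ be connected smooth affinoids over $\Cp$ of dimension $\geq2$. If the pro-$p$ groups $\Pi^c(X)$ and $\Pi^c(Y)$ are isomorphic, then $Y\cong X^\tau$ for some $\tau\in\Gamma$.
\end{Corollary}

\begin{proof}
We have $H^1(X,\Zp)=\Hom_{\rm cont}(\Pi^c(X),\Zp)$. Let $a_i,b_i$, $1\leq i\leq k$, be elements of this group. The class $\sum_ia_i\cup b_i\in H^2(X,\Zp)$ is the obstruction to lifting $(a_i,b_i)_i:\pi_1(X)\to\Zp^{2k}$ to the Heisenberg group over $\Zp$ of dimension $2k+1$. Any lift factors through $\Pi^c(X)$. The class vanishes in $H^2(X,\Qp)$ if and only if $(p^ma_i,b_i)_i$ lifts for some $m$. So $\Pi^c(X)$ determines $H^1(X)$ together with the kernel of the cup product, and Theorem \ref{torelli} applies.
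\end{proof}

We turn to Drinfeld's space, and write $\cX_K$ for $\cX$ when the field varies. By a theorem of Berkovich \cite{Be}, the group of $\Cp$-automorphisms of $\cX_K$ is ${\rm PGL}_{d+1}(K)$.

\begin{Lemma}\label{field}
If $\cX_K$ and $\cX_{K'}$ are isomorphic over $\Cp$, then $K=K'$ as subfields of $\Cp$. The group of semilinear automorphisms of $\cX_K$ is ${\rm PGL}_{d+1}(K)\rtimes\Gamma(K)$.
\end{Lemma}

\begin{proof}
Let $x=[x_0:\cdots:x_d]$ be a classical point of $\cX_K$. The $x_i$ are a basis of a $K$-subspace $\Lambda\subset\Cp$. The set $L_x=\{t\in\Cp:t\Lambda\subset\Lambda\}$ is a finite field extension of $K$. A matrix in $G$ has the eigenvector $(x_i)$ with eigenvalue $t$ exactly when it describes multiplication by $t$ on $\Lambda$. So the stabilizer of $x$ in ${\rm PGL}_{d+1}(K)$ is $L_x^\times/K^\times$. The traces of its elements on the tangent space at $x$ are the numbers
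$$t^{-1}\,{\rm Tr}_K(t\,|\,\Lambda)-1,\qquad t\in L_x^\times.$$

Suppose that the stabilizer is not trivial, and let $L'\subset L_x$ be the field generated by these numbers. It contains the affine $K$-hyperplane $\{t\in L_x:{\rm Tr}_K(t\,|\,\Lambda)=1\}$, which has positive dimension. Taking quotients of differences, we see that $K\subset L'$. The hyperplane spans $L_x$ over $K$, so $L'=L_x$.

Every extension of $K$ of degree $d+1$ is of the form $L_x$. Among these are an unramified and a totally ramified one. Thus $K$ is the intersection of the trace fields $L'$ of all points with non-trivial stabilizer. By Berkovich's theorem, this description depends only on the rigid variety $\cX_K$ over $\Cp$. This proves the first claim. The second follows from $(\cX_K)^\tau=\cX_{\tau(K)}$.
\end{proof}

We can now prove part ii) of the main theorem.

\begin{Theorem}\label{drinfeld}
Let $d\geq2$ and $\mathcal G=\Qp^\times\times({\rm PGL}_{d+1}(K)\rtimes\Gamma(K))$.

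a) Every automorphism of the abstract graded ring $H^\ast(\cX)$ agrees on $H^1(\cX)$ with a unique element of $\mathcal G$.

b) The group of continuous automorphisms of the graded ring $H^\ast(\cX)$ is $\mathcal G$.

c) The Drinfeld spaces attached to $(K,d)$ and $(K',d')$, with $d,d'\geq2$, have isomorphic graded cohomology rings if and only if $d=d'$ and $K\cong K'$.
\end{Theorem}

\begin{proof}
By Theorem \ref{comparison} and Lemma \ref{beta}, the map $\omega$ is injective on $H^s(\cX)$. For $1\leq s\leq d$ its image consists of the closed forms whose class lies in $c_s^{-1}\Hom(v_s,\Qp)\subset\Hom(v_s,\Cp)$.

a) Let $\Phi$ be an automorphism. By Theorem \ref{torelli} and Lemma \ref{field}, after composing it with an element of ${\rm PGL}_{d+1}(K)\rtimes\Gamma(K)$ we may assume that $\omega\circ\Phi=\lambda\omega$ on $H^1(\cX)$. Then multiplication by $\lambda$ preserves the non-zero space $\Hom(v_1,\Qp)$. So $\lambda\in\Qp^\times$, and $\Phi=\lambda$ on $H^1(\cX)$ because $\omega$ is injective. Uniqueness follows from Theorem \ref{torelli}.

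b) The group $\mathcal G$ acts by continuous automorphisms. By a) it suffices to show that the subring $R^\ast$ generated by $H^1(\cX)$ over $\Qp$ is dense. Every exact $s$-form is a finite sum of forms $df_1\wedge\cdots\wedge df_s=\omega(e(f_1)\cup\cdots\cup e(f_s))$. Hence $R^s$ contains the kernel of the open surjection $H^s(\cX)\to\Hom(v_s,\Qp)$. It also contains the classes $\kappa(l_1/l_0)\cup\cdots\cup\kappa(l_s/l_0)$. By Theorem \ref{comparison} c), their images have no common zero in $v_s$ other than $0$. So they span a dense subspace of $\Hom(v_s,\Qp)$, and $R^s$ is dense in $H^s(\cX)$.

c) By Theorem \ref{torelli} and Lemma \ref{field}, the rings are isomorphic if and only if $d=d'$ and $K'=\tau(K)$ for some $\tau\in\Gamma$.
\end{proof}

\begin{Remark}\label{sharp}
Theorem \ref{torelli} fails in dimension one. For both the affine line and the open unit disc, $H^1$ is a $\Qp$-vector space of dimension $2^{\aleph_0}$ and $H^s=0$ for $s\geq2$ \cite{CN1}. It fails for proper varieties, since the Hirzebruch surfaces all have isomorphic rational cohomology rings. It also fails for de Rham cohomology and for $\ell$-adic pro-\'etale cohomology with $\ell\neq p$, which do not distinguish $\bbA^d$ from the open polydisc.
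\end{Remark}

\end{document}
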